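\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{athm}{Theorem}
\renewcommand{\theathm}{\Alph{athm}}
\newtheorem{acoro}[athm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{construction}[lem]{Construction}
\newtheorem{eg}[lem]{Example}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\CG}{\mathrm C\Gamma}
\newcommand{\Hur}{\mathrm{Hur}}
\newcommand{\CHur}{\mathrm{CHur}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\colim}{colim}

\begin{document}
\title{\bfseries Optimal stability slopes for configuration-section spaces and Hurwitz spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
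\maketitle

\begin{abstract}
Palmer and Tillmann proved homological stability for configuration-section spaces when the charge of the particles is fixed by all monodromy. We remove this hypothesis. In dimensions at least $3$, stability holds for every bundle and every charge in the range $n\geq 2i+1$, which is sharp in each degree $i$. On surfaces it holds in the range $n>3(i+r)$ whenever the charge has a finite monodromy orbit, of size $r$. The coefficient $3$ of $i$ cannot be lowered, and finiteness cannot be dropped.

In particular, Hurwitz spaces of connected covers are integrally stable with slope $\frac13$ for every finite group.
\end{abstract}

\section{Introduction}

When a point singularity of a field travels around a loop, it may come back with a different charge. This is the main obstacle to homological stability for spaces of singular fields, and in particular for Hurwitz spaces, where a branch point changes its charge by circling another one.

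Let $M$ be a smooth connected manifold of dimension $d\geq2$ with a basepoint $*\in\partial M$, and let $\xi\colon E\to M$ be a fibre bundle with based fibre $(X,x_0)$ over $*$. The \emph{configuration-section space} $\CG^*_k(M;\xi)$ of Palmer and Tillmann \cite{PT} consists of pairs $(z,s)$, where $z\subset\mathring M$ is a set of $k$ \emph{particles} and $s$ is a section over $M\smallsetminus z$ with $s(*)=x_0$. For each $a\in\pi_{d-1}(X)$ there is a stabilisation map $h_a$, which adds a particle of charge $a$ near $*$.

\paragraph{Types of particles.}
Fix an orientation of $M$ at $*$. A path in $M\smallsetminus z$ from $*$ to a small sphere around a particle orients that sphere, and $s$ then determines an element of $\pi_{d-1}(X)$, the \emph{charge} along the path. The \emph{monodromy group} of $(z,s)$ is
\[
s_*\pi_1(M\smallsetminus z,*)\leq\pi_1(E,x_0).
\]
We let $\pi_1(E)$ act on $\pi_{d-1}(X)$ in the usual way, composed with inversion for loops that reverse the orientation of $M$. The charges of a given particle along all paths form one orbit of the monodromy group, which we call its \emph{type}. For $O\subseteq\pi_{d-1}(X)$, define
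\[
\CG_n[O]\subseteq\bigsqcup_k\CG^*_k(M;\xi)
\]
to consist of those $(z,s)$ for which $O$ is an orbit of the monodromy group and exactly $n$ particles have type $O$. There may be any number of particles of other types. This is a union of path-components, and for a given $a$ every path-component lies in exactly one $\CG_n[O]$ with $a\in O$.

\paragraph{Homological stability.}
Our results concern the maps
\begin{equation}\label{eq:stab}
(h_a)_*\colon H_i(\CG_n[O];\bZ)\longrightarrow H_i(\CG_{n+1}[O];\bZ),\qquad a\in O.
\end{equation}
If $d=2$ and $|O|>1$ we take $n\geq1$, so that $h_a$ preserves the monodromy group.

\begin{athm}\label{thm:A}
Suppose that $d\geq3$ and $O$ is arbitrary, or that $d=2$ and $|O|=1$. Then \eqref{eq:stab} is surjective for $n\geq2i$ and an isomorphism for $n>2i$.
\end{athm}

\begin{athm}\label{thm:B}
Suppose that $d=2$ and $O$ is finite. Then \eqref{eq:stab} is surjective for $n\geq3(i+|O|)$ and an isomorphism for $n>3(i+|O|)$.
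\end{athm}

The bundle is arbitrary in both theorems. The manifold need not be orientable, the fibre need not be aspherical and the monodromy group need not be finite. Since $h_a$ maps components to components, both theorems also hold for each component of the target and its preimage.

\begin{athm}\label{thm:C}
These results are optimal in the following sense.
\begin{enumerate}
\item[\textup{(i)}] For each $d\geq2$ there is an example with $|O|=1$ in which \eqref{eq:stab} is not injective whenever $n=2i$, and one in which it is not surjective whenever $n=2i-1$.
\item[\textup{(ii)}] For $M=D^2$, $X=BS_3$ and $O$ the set of transpositions, there are no $\lambda<3$ and $\mu$ such that \eqref{eq:stab} is an isomorphism, even rationally, for all $n>\lambda i+\mu$.
\item[\textup{(iii)}] For $M=D^2$, $X=S^1\vee S^1$ and $O$ the conjugacy class of a free generator $a$, the map \eqref{eq:stab} is not surjective on $H_0$ for any $n\geq1$.
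\end{enumerate}
\end{athm}

Part (i) confirms the expectation of \cite[\S1]{PT} that the stabilisation maps need not be split-injective on homology. We do not claim that the additive constant $3|O|$ in Theorem \ref{thm:B} is optimal. It cannot be replaced by an absolute constant, since $m-1$ transpositions are needed to generate $S_m$.

\begin{eg}[\emph{Relation with \cite{PT}}]
Theorem A of \cite{PT} assumes that the set of allowed charges has a single preimage $a\in\pi_{d-1}(X)$. It gives integral isomorphisms for $n\geq2i+4$, and isomorphisms with field coefficients for $n\geq2i+2$. The spaces considered there are unions of components of $\CG_n[\{a\}]$, so Theorem \ref{thm:A} contains that result and improves both ranges to $n\geq 2i+1$.
\end{eg}

\paragraph{Hurwitz spaces.}
Let $c_1,\dots,c_m$ be distinct conjugacy classes of a group $G$. The Hurwitz space $\CHur_{n_1,\dots,n_m}$ parametrises connected based $G$-covers of the disc with $n_j$ branch points of class $c_j$. It is weakly equivalent to a union of components of the configuration-section space for $M=D^2$ and $X=BG$ \cite[\S3]{PT}, so Theorem \ref{thm:B} gives the following.

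\begin{acoro}\label{cor:D}
If $c_1$ is finite, then adding a branch point with monodromy $a\in c_1$ induces an isomorphism
\[
H_i(\CHur_{n_1,n_2,\dots,n_m};\bZ)\cong H_i(\CHur_{n_1+1,n_2,\dots,n_m};\bZ)\qquad\text{for }n_1>3(i+|c_1|).
\]
\end{acoro}

Say that a range $n>\lambda i+\mu$ has \emph{slope} $1/\lambda$. Ellenberg, Venkatesh and Westerland \cite{EVW} proved rational stability for non-splitting classes, and Bianchi and Miller \cite{BM} proved a polynomial form of stability for all classes. Landesman and Levy proved integral stability for all finite racks \cite[Theorem 1.4.1]{LL1}, and then for covers of punctured curves \cite{LL2}. Their slope depends on $c_1$ and tends to zero as $|c_1|$ grows.

Ma \cite{Ma} recently obtained much better rational slopes by extrapolating from finitely many homology groups. For reflections in $A\rtimes\bZ/2$, with $A$ abelian of odd order and rank $\rho$, the slope obtained there is $1/(2\rho+3)$. For transpositions in $S_3$ a computer calculation gives $9/29$, and $1/3$ is the expected value. Corollary \ref{cor:D} gives slope $1/3$ integrally for all groups, and Theorem \ref{thm:C}(ii) shows that this is the exact value for $S_3$.

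\paragraph{Method.}
We resolve by arcs from the boundary to the particles, as in \cite{HW,KM,Kra}. Stability follows if the complex of arcs of charge $a$ is highly acyclic. For $d\geq3$ this is a matter of general position. On a surface, what one controls directly is the complex of arcs with arbitrary charge in $O$, which underlies \cite{EVW,BM}.

The new idea is to interpolate between the two complexes, using arcs with charge in an arbitrary subset $A\subseteq O$, and to remove one charge at a time. Consider the lowest homology group of the complex for $A$ that is not yet known to vanish. Charges in $A$ act on it by zero, and we show that charges outside $A$ act surjectively. If some $v\notin A$ does not normalise $A$, a braid relation makes the composite of two of these surjections zero. If $v$ does normalise $A$, then it acts both injectively and locally nilpotently. In either case the group vanishes. Combining a descending induction with the vanishing of a localisation is an idea of \cite{LL1}, where it is applied to iterated cofibres of central elements.

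\paragraph{Outline.}
Section \ref{s:fingers} constructs the resolutions, and Section \ref{s:acyclic} proves two acyclicity statements for them. Theorems \ref{thm:A} and \ref{thm:B} are proved in Section \ref{s:stability}, without using any earlier stability theorem. Theorem \ref{thm:C} is proved in Section \ref{s:sharp}.

\section{Stabilisation maps and resolutions}\label{s:fingers}

Fix a chart $\bR^{d-1}\times[0,\infty)\subseteq M$ and a trivialisation of $\xi$ over it. Let $I\subset\partial M$ be the interval $[0,3]$ on the first axis, and take its right endpoint to be $*$. Let $\Gamma$ be the space of all $(z,s)$, with any number of particles, such that $s|_I=x_0$. The forgetful map from $\Gamma$ to the configuration space of $\mathring M$ is a fibration, whose fibres are the corresponding spaces of sections \cite[\S3]{PT}. Since $I$ is contractible, $\Gamma$ is weakly equivalent to $\bigsqcup_k\CG^*_k(M;\xi)$, and from now on we regard $\CG_n[O]$ as a subspace of $\Gamma$.

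We write $\pi=\pi_{d-1}(X)$ multiplicatively. When $d=2$ we have $\pi_2(M)=0$, so $\pi\leq\pi_1(E)$. In this case we traverse small circles clockwise, so that adjacent particles above $I$, with charges $b$ on the left and $v$ on the right, have total charge $bv$.

\begin{defn}[\emph{Fingers}]
Let $\Delta$ be the closed unit half-ball in the chart, and $o=(0,\dots,0,\frac12)$. A \emph{finger} is a smooth embedding $e\colon\Delta\to M\smallsetminus\partial I$ such that $e^{-1}(\partial M)$ is the flat face of $\Delta$, $e(0)\in I$, and the derivative at $0$ is a positive diagonal matrix. Its \emph{core} is the image of the segment from $0$ to $o$. It is a finger \emph{for} $(z,s)$ if $e^{-1}(z)=\{o\}$.
\end{defn}

A smooth embedded arc from the interior of $I$ to a particle, starting perpendicularly and otherwise avoiding $z\cup\partial M$, is always the core of a finger for $(z,s)$.

Let $Q$ be the space of pairs $(f,g)$, where $f\colon\Delta\to M\smallsetminus\{0\}$ is a map with $f(0)\in I$, and $g\colon\Delta\smallsetminus\{o\}\to E$ is a lift of $f$ with $g(0)=x_0$. Forgetting $g$ is a Serre fibration onto a contractible space, so $Q\simeq\Omega^{d-1}X$. For each $b\in\pi=\pi_0(Q)$, choose a representative $q_b$ with $f$ constant at $*$. A finger $e$ for $(z,s)$ gives a point $(e,se)\in Q$, whose component is the charge $b$ along its core. A \emph{label} on $e$ is a path in $Q$ from $(e,se)$ to $q_b$.

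\begin{defn}[\emph{The resolution}]
For a word $w=w_1\cdots w_l$ in the alphabet $\pi$, let $R(w)$ be the space of points $y\in\Gamma$ together with labelled fingers $e_1,\dots,e_l$ for $y$, of charges $w_1,\dots,w_l$, with disjoint cores and $e_1(0)<\dots<e_l(0)$. Thus $R(\varnothing)=\Gamma$. The face map $d_j$ forgets the $j$-th finger.
\end{defn}

By isotopy extension, $R(w)\to\Gamma$ is a Serre fibration.

\begin{defn}[\emph{Stabilisation maps}]
Choose a radial diffeomorphism $\iota\colon M\smallsetminus\{0\}\to M\smallsetminus\Delta$ that is the identity outside radius $2$. Using the trivialisation, it transports sections, fingers and labels. Fix a small finger $e_0$ inside the open unit half-ball. Let $T\simeq\Omega^{d-1}X$ be the space of maps $\Delta\smallsetminus\{e_0(o)\}\to X$ equal to $x_0$ on $I\cap\Delta$ and on the round face of $\Delta$. For each $b\in\pi$, fix $\alpha_b\in T$ of charge $b$, and a label on $e_0$ for $\alpha_b$. Define
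\[
h_b\colon R(w)\to R(w)\qquad\text{and}\qquad\hat h_b\colon R(w)\to R(bw)
\]
as follows. Both apply $\iota$ and fill $\Delta$ with the particle $e_0(o)$ and the section $\alpha_b$. The second also adjoins the labelled finger $e_0$. For a word $u$, put $\hat h_u=\hat h_{u_1}\cdots\hat h_{u_l}$.
\end{defn}

On $\Gamma$, the map $h_b$ is the boundary connected sum with a one-particle disc, so it is a model for the stabilisation map of \cite{PT}. By van Kampen's theorem it preserves the monodromy group if $d\geq3$, and adjoins $b$ to it if $d=2$. By construction,
\begin{equation}\label{eq:faces}
d_1\hat h_b=h_b,\qquad d_{j+1}\hat h_b=\hat h_bd_j,\qquad d_jh_b=h_bd_j.
\end{equation}

\begin{lem}\label{l:cut}
\textup{(i)} Each $\hat h_b\colon R(w)\to R(bw)$ is a weak equivalence.

\textup{(ii)} Put $b'=v^{-1}bv$. There are homotopies $h_b\hat h_v\simeq\hat h_vh_{b'}\colon R(w)\to R(vw)$, for all $w$, that commute with forgetting the fingers belonging to $w$.
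\end{lem}
\begin{proof}
(i) It suffices to show that $\hat h_w\colon\Gamma\to R(w)$ is a weak equivalence for every $w$. Let $U_l$ be defined like $R(w)$, but with arbitrary charges and no labels. Then $R(w)$ is the homotopy fibre of $U_l\to Q^l$ over $(q_{w_1},\dots,q_{w_l})$. Iterated gluing gives a map
\[
\phi\colon T^l\times\Gamma\to U_l,
\]
whose composite to $Q^l$ is the projection to $T^l$ followed by a weak equivalence. Taking homotopy fibres, it is enough to show that $\phi$ is a weak equivalence.

By shrinking fingers towards their cores, we may replace $U_l$ by the subspace where the whole fingers are disjoint. This fibres over the space of disjoint fingers with $e_1(0)<\dots<e_l(0)$, which is weakly contractible, as one sees by shrinking the fingers towards $e_j(0)$ and linearising. So we may replace $U_l$ by the fibre over $(e_0,\iota e_0,\dots,\iota^{l-1}e_0)$.

This fibre in turn fibres over the configuration space of the complement of these fingers in $\mathring M$. The map $\phi$ covers the map of configuration spaces induced by $\iota^l$, which is an isotopy equivalence from $\mathring M$ to that complement. On fibres, $\phi$ is the inclusion of the sections that are constant on $I$ and on $l$ concentric hemispheres into those that are constant on $I$. Each hemisphere is a disc meeting $I$ in one point, so this inclusion is a weak equivalence.

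(ii) Both maps apply $\iota^2$ and then fill a larger half-ball with two particles, a section that is constant on $I$ and on the round face, and one labelled finger of charge $v$. A path between the two fillings gives the required homotopies. By the argument for (i), applied to this half-ball, the space of such fillings is weakly equivalent to the space of one-particle fillings without a finger. Its components are therefore distinguished by the total charge. The two total charges are $bv$ and $vb'$, which are equal.
\end{proof}

\begin{defn}[\emph{The associated complexes}]
For $A\subseteq\pi$ and a subspace $Y\subseteq\Gamma$, let $C^A(Y)$ be the complex with
\[
C^A(Y)_t=\bigoplus_{l\geq0}\ \bigoplus_{w\in A^l}C^{\mathrm{sing}}_{t-l}(R(w)|_Y),\qquad
\partial=\sum_{j=1}^l(-1)^{j-1}d_j+(-1)^l\partial^{\mathrm{sing}}.
\]
\end{defn}

If $Y$ is a union of path-components, filtering by the skeleta of a CW approximation of $Y$ gives a Serre spectral sequence
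\begin{equation}\label{eq:serre}
H_p\bigl(Y;\ y\mapsto H_t(C^A(y))\bigr)\Longrightarrow H_{p+t}(C^A(Y)).
\end{equation}
The same holds for any subcomplex spanned by path-components of the spaces $R(w)$. From \eqref{eq:faces} we obtain
\begin{equation}\label{eq:homotopy}
\partial\hat h_b+\hat h_b\partial=h_b.
\end{equation}

When $d=2$, the \emph{residual group} of a point of $R(w)$ is $s_*\pi_1(M\smallsetminus(z\cup\text{cores}),*)$. It is constant on path-components and is unchanged by $\hat h_b$.

\begin{lem}\label{l:residual}
Let $d=2$. The monodromy group of a point of $R(w)$ is generated by its residual group and the letters of $w$. The face map $d_j$ adjoins to the residual group the element $g^{-1}w_jg$, where $g$ is the product $w_{j+1}\cdots w_l$.
\end{lem}
\begin{proof}
By Lemma \ref{l:cut}(i) it suffices to consider a point $\hat h_w(y)$, whose residual group is the monodromy group of $y$. It lies over $h_{w_1}\cdots h_{w_l}(y)$, which gives the first claim. Applying $d_j$ replaces $\hat h_{w_j}$ by $h_{w_j}$. Moving this factor to the right with Lemma \ref{l:cut}(ii) gives the second claim.
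\end{proof}

\section{Acyclicity}\label{s:acyclic}

We first reduce to discrete complexes, by a homological version of a technique of Galatius and Randal-Williams \cite[\S5]{GRW}.

An \emph{open system} $W$ is a space $V$ with open subsets $W_l\subseteq V^l$ that are closed under deleting entries, where $W_0$ is a point. It has a total complex $C(W)$, defined as above. For example, $C^A(y)$ comes from an open system in which $V$ is the space of labelled fingers for $y$ with charge in $A$. A map of open systems is a continuous map on $V$ that respects the subsets $W_l$.

\begin{lem}\label{l:discrete}
Let $W^0\to W^1\to\cdots$ be maps of open systems, and let $n\leq\infty$. For $\sigma\in W^j_l$, let $K_\sigma$ be the colimit, over $k\geq j$, of the chain complexes whose basis in degree $t$ is the set of tuples $\tau$ with $\sigma\tau\in W^k_{l+t}$. Suppose that $H_t(K_\sigma)=0$ for $t<n-l$, for all $j,l\geq0$ and all $\sigma$. Then $\colim_jH_t(C(W^j))=0$ for $t<n$.
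\end{lem}
\begin{proof}
The sets $U^j_{l,\tau}=\{\sigma\in W^j_l:\sigma\tau\in W^j\}$ are open. Form the total complex
\[
D^j=\bigoplus_{l,\tau}C_*^{\mathrm{sing}}(U^j_{l,\tau}),
\]
using the singular differential and the faces of both $\sigma$ and $\tau$. The terms with $\tau=\varnothing$ form the subcomplex $C(W^j)$, and concatenation is a natural retraction onto it. So it suffices to treat $D^j$. Filtering by $l$, we must show for fixed $l$ that $\colim_j\bigoplus_\tau C_*^{\mathrm{sing}}(U^j_{l,\tau})$ is acyclic in degrees below $n-l$.

Write a cycle of such a degree as a finite sum $\sum f\otimes c_f$, where $f$ is a singular simplex of $W^j_l$ and $c_f$ is a combination of tuples $\tau$. If $f$ has the largest dimension $p$ that occurs, then $c_f$ is a cycle. For each $\sigma$ in the image of $f$, it bounds a finite chain of $K_\sigma$. By openness, the same chain serves on a neighbourhood of $\sigma$. So after barycentric subdivision, and after increasing $j$, one chain serves on the whole of each $p$-simplex. Subtracting the resulting boundary lowers $p$, and we finish by induction on $p$.
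\end{proof}

In our applications a tuple of fingers is ordered by its starting points. Hence $K_\sigma$ is the augmented chain complex of a simplicial complex, \emph{graded by the number of vertices}. Its vertices start in the open interval $J\subset I$ to the right of $\sigma$, and their cores avoid the union $\Theta$ of the cores of $\sigma$. In the inductions below we fix $J$ and allow more general obstacles $\Theta$.

We will repeatedly write a cycle as $c=e*c'+c''$, where $c'$ and $c''$ do not involve the vertex $e$. Then $c'$ is a cycle in the link of $e$. The following move on surfaces is of the kind used in \cite{Hat,HW}.

\begin{construction}[\emph{Pushing over a disc}]\label{c:push}
Let $d=2$, and let $\beta$ be a closed disc in the interior, disjoint from $\Theta$ and from the cores in a cycle $c$. Let $\lambda$ be a core from $J$ to a particle in $\beta$ that avoids $\Theta$, meets $\beta$ in a terminal segment, and is in general position with the cores in $c$.

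Suppose that $\lambda$ meets these cores. Choose a vertex $e$ whose core $\gamma$ passes through the last crossing point along $\lambda$, and write $c=e*c'+c''$. Let $N$ be a thin regular neighbourhood of the union of $\gamma$, $\beta$ and the part of $\lambda$ after this crossing. It is a disc that meets the boundary in a subinterval of $J$ and avoids $\Theta$ and the cores in $c'$. Inside $N$, take a parallel copy of $\gamma$ on the side facing $\beta$, ending at the same particle, and push it along $\lambda$ and over $\beta$. The resulting core $\gamma'$ crosses $\lambda$ one time fewer than $\gamma$ does.

Suppose that $\gamma'$ is the core of a vertex $e'$, and that $c'=\partial x$ for some $x$ such that $e*x$ and $e'*x$ are chains of our complex. Then
\[
c+\partial\bigl((e-e')*x\bigr)=e'*c'+c''.
\]
The vertices of this homologous cycle have fewer crossings with $\lambda$ in total.
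\end{construction}

\begin{prop}\label{p:conn}
Let $y\in\Gamma$ and $A\subseteq\pi$, and suppose that $y$ has $n$ particles whose type meets $A$. If $d=2$, assume that $A$ is invariant under the monodromy group of $y$. Then $H_t(C^A(y))=0$ for $t<n$.
\end{prop}
\begin{proof}
Let $\Theta$ be a union of $l$ disjoint cores. Let $K(\Theta)$ be the complex whose simplices are the finite sets of labelled fingers starting in $J$, with charges in $A$, whose cores avoid each other and $\Theta$. By Lemma \ref{l:discrete} for a constant sequence, it suffices to show that $H_t(K(\Theta))=0$ for $t<n-l$. We use induction on $t$, for all $\Theta$ at once.

Let $c$ be a cycle of degree $t$. Since $l<n$, there is a particle $p\notin\Theta$ whose type meets $A$. If a vertex $e$ of $c$ ends at $p$, write $c=e*c'+c''$. By induction, $c'=\partial x$ in $K(\Theta\cup\mathrm{core}(e))$. Then $c+\partial(e*x)=c''+x$, and no vertex of $x$ ends at $p$. Repeating this, we may assume that no vertex of $c$ ends at $p$.

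If $d\geq3$, choose a path from $J$ to $p$ with charge in $A$. By general position it may be taken to be a core that avoids $\Theta$ and the cores in $c$. This gives a vertex that cones off $c$.

If $d=2$, choose any core $\lambda$ from $J$ to $p$ that avoids $\Theta$ and is in general position, and a small disc $\beta$ around $p$. Apply Construction \ref{c:push}. There is a core that runs between $\gamma$ and $\gamma'$ and then along $\lambda$ to $p$. Since $A$ is invariant, this core, $\gamma'$ and $\lambda$ all have charges in $A$. If $e''$ is a vertex with this core, we may take $x=e''*c'$. After finitely many steps $c$ avoids $\lambda$, which cones it off.
\end{proof}

For the rest of this section let $d=2$. Fix a subgroup $G\leq\pi_1(E)$ and a finite $G$-orbit $O\subseteq\pi$ that is contained in $G$.

\begin{defn}[\emph{Arcs with full complement}]
For $H\leq G$, let $Y_n(H)\subseteq\Gamma$ consist of the points with monodromy group $H$ and exactly $n$ particles whose type is contained in $O$. For $A\subseteq O$, let
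\[
F^A_n(H)\subseteq C^A(Y_n(H))
\]
be spanned by the components with residual group $H$. It is a subcomplex, since face maps can only enlarge the residual group. We abbreviate $F^A_n=F^A_n(G)$. For $b\in O$, the map $h_b$ induces $[b]\colon H_t(F^A_n)\to H_t(F^A_{n+1})$.
\end{defn}

The next lemma is related to the filtration arguments of \cite{LL1}. For simply branched covers of the disc, an estimate of this kind with a better constant is proved in \cite{Wen}.

\begin{lem}\label{l:full}
For $H\leq G$, we have $H_t(F^O_n(H))=0$ for $t<n-|H\cap O|$.
\end{lem}
\begin{proof}
We use induction on $|H\cap O|$. By Proposition \ref{p:conn} and \eqref{eq:serre}, the complex $C=C^O(Y_n(H))$ is acyclic in degrees below $n$.

Define the \emph{level} of a component of $R(w)$ with residual group $H'$ to be the position $l$ of the last letter of $w$ not in $H'$, or $0$ if there is none. By Lemma \ref{l:residual}, a face $d_j$ with $j>l$ preserves $H'$ and the level, and a face with $j\leq l$ lowers the level. By the same lemma, the part of level $0$ is $F^O_n(H)$.

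By Lemma \ref{l:cut}(i), the maps $\hat h_u$ identify the graded piece of level $l\geq1$, up to quasi-isomorphism and a shift of degree by $l$, with
\[
\bigoplus_{(H',u)}F^O_{n-l}(H'),\qquad u\in O^l,\quad u_l\notin H',\quad\langle H',u_1,\dots,u_l\rangle=H.
\]
Here $|H'\cap O|<|H\cap O|$. By induction, $H_{t+1}(C/F^O_n(H))=0$ for $t<n-|H\cap O|$. The long exact sequence now gives the result.
\end{proof}

The next proposition plays the role of the localisation result in \cite{LL1}. Its proof moves arcs across a subsurface that the monodromy cannot detect, as in Putman's work on partial Torelli groups \cite{Put}.

\begin{prop}\label{p:torsion}
Let $\varnothing\neq A\subseteq O$ and $v\in O$. Every element of $H_t(F^A_n)$ is annihilated by a power of $[v]$.
\end{prop}
\begin{proof}
For $y\in Y_n(G)$, let $W^j$ be the open system of tuples of labelled fingers for $h_v^j(y)$ with charges in $A$ and residual group $G$. By the colimit of the spectral sequences \eqref{eq:serre}, it suffices to show that $\colim_jH_*(C(W^j))=0$ for every $y$. We verify the hypothesis of Lemma \ref{l:discrete} with $n=\infty$.

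Use $\iota$ to regard the surfaces $M\smallsetminus\{0\}$ carrying the $h_v^j(y)$ as an increasing sequence $S_0\subset S_1\subset\cdots$. Let $S$ be their union, and $z$ its infinite set of particles. The group $\pi_1(S\smallsetminus z,*)$ acts on $O$ through $G$. Call a compact set $\Theta\subset S\smallsetminus\{*\}$ \emph{good} if $\pi_1(S\smallsetminus(z\cup\Theta),*)$ acts transitively on $O$.

A union of disjoint cores with charges in $O$ is good if and only if its residual group in $S_j$ is $G$ for large $j$. Indeed, that group contains $v$ for large $j$. If it is transitive on $O$ then it contains $O$, and so it equals $G$ by Lemma \ref{l:residual}. The converse is clear.

Let $\Theta$ be a good finite disjoint union of cores and of discs that meet $\partial S$ in a subinterval of $I$. Its complement is connected. Let $K(\Theta)$ be defined as in the proof of Proposition \ref{p:conn}, keeping only the simplices $\tau$ for which $\Theta\cup\tau$ is good, where $\tau$ also denotes the union of its cores. We show that $H_t(K(\Theta))=0$ by induction on $t$, for all such $\Theta$ at once.

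\emph{Choice of a disc.} Let $c$ be a cycle of degree $t$. Choose $j$ so that $S_j$ contains $\Theta$, the cores in $c$, and finitely many loops witnessing that $\Theta\cup\tau$ is good for each simplex $\tau$ of $c$. Let $\beta\subset S\smallsetminus S_j$ be a standard disc around the next $m=|O|!$ particles. Then
\begin{equation}\label{eq:good}
\Theta\cup\tau\cup\beta\ \text{ is good for each simplex $\tau$ of $c$.}
\end{equation}
The monodromy of $\partial\beta$ is conjugate to $v^m$, which acts trivially on $O$. So the action on $O$ factors through $\pi_1(S^+)$, where $S^+=(S\smallsetminus z)\cup\beta$. This has two consequences. First, pushing a path with charge in $O$ over $\beta$ does not change its charge. Second, \eqref{eq:good} says exactly that $\pi_1(S^+\smallsetminus(\Theta\cup\tau))$ is transitive on $O$.

\emph{Choice of an arc.} Since $\Theta\cup\beta$ is good, there is a generic immersed path $\lambda$ from $J$ to a particle in $\beta$ that avoids $\Theta$, meets $\beta$ in an embedded terminal segment, and has charge in $A$. At its last passage through a double point, push the earlier strand along the remainder of $\lambda$ and over $\beta$. This removes one double point and preserves the charge. So we may take $\lambda$ to be a core, in general position with the cores in $c$.

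\emph{Removing crossings.} Apply Construction \ref{c:push}. The new core $\gamma'$ has the same charge as $\gamma$. Once $\beta$ is filled in, $N$ is a regular neighbourhood of both $\gamma$ and $\gamma'$. Hence replacing $\gamma$ by $N$ or by $\gamma'$ does not change the image of $\pi_1(S^+\smallsetminus(\Theta\cup\tau))$ in $\pi_1(S^+)$. It follows that $\Theta\cup N$ is good, that $c'$ is a cycle of $K(\Theta\cup N)$, and that $e'*c'+c''$ again satisfies \eqref{eq:good}. By induction $c'=\partial x$ in $K(\Theta\cup N)$. Both $e*x$ and $e'*x$ are chains of $K(\Theta)$, since $\gamma,\gamma'\subset N$.

After finitely many steps $c$ avoids $\lambda$. The set $\lambda\cup\beta$ is a disc in $S^+$ tethered to the boundary, so deleting it does not change the image of $\pi_1$ either. By \eqref{eq:good}, a vertex with core $\lambda$ therefore cones off $c$ in $K(\Theta)$.
\end{proof}

\section{Vanishing lines and stability}\label{s:stability}

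Theorem \ref{thm:B} rests on the following estimate, which we prove at the end of the section.

\begin{prop}\label{p:key}
Let $d=2$, let $G$ and $O$ be as above, and let $\varnothing\neq A\subseteq O$. Then
\[
H_t(F^A_n)=0\qquad\text{for }n>3t+3|O|-2|A|.
\]
\end{prop}

We pass from vanishing to stability by Quillen's argument, in the following form.

\begin{lem}\label{l:quillen}
Let $Y_n\subseteq\Gamma$, for $n\geq0$, be unions of path-components with $h_a(Y_n)\subseteq Y_{n+1}$. Let $P_n\subseteq C^{\{a\}}(Y_n)$ be the subcomplex spanned by the components of the spaces $R(a^l)$ that meet $\hat h_a^l(Y_{n-l})$. Let $f(t)=\lambda t+\mu$ for integers $\lambda\geq2$ and $\mu\geq0$, and suppose that
\[
H_{t+l}(P_{n+1})=0\qquad\text{for }t\geq0,\ l\in\{0,1\}\text{ and }n\geq f(t)+l.
\]
Then $(h_a)_*\colon H_t(Y_n)\to H_t(Y_{n+1})$ is surjective for $n\geq f(t)$ and injective for $n>f(t)$.
\end{lem}
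\begin{proof}
Filter $P_{n+1}$ by the number of fingers. By Lemma \ref{l:cut}(i) we obtain a spectral sequence
\[
E^1_{l,t}=H_t(Y_{n+1-l})\Longrightarrow H_{l+t}(P_{n+1}).
\]
By \eqref{eq:faces} and Lemma \ref{l:cut}(ii), each face map induces $(h_a)_*$. So the differential leaving $E^1_{l,t}$ is $(h_a)_*$ for odd $l$ and zero for even $l$. The conclusion in degree $t$ is therefore equivalent to
\[
E^2_{l,t}=0\qquad\text{whenever }n\geq f(t)+l,
\]
and this holds for all $l$ once it holds for $l=0,1$ and all $n$.

We use induction on $t$. For $l\in\{0,1\}$ the abutment vanishes, and no higher differential leaves $E_{l,t}$. The source of an incoming $d^j$, with $j\geq2$, is a subquotient of $E^2_{l+j,t-j+1}$. This vanishes by induction, because $f(t-j+1)+l+j\leq f(t)+l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Take $Y_n=\CG_n[O]$. Under either hypothesis, $h_a^l(y)\in Y_n$ if and only if $l\leq n$ and $y\in Y_{n-l}$. For $d=2$ this holds because a group $H$ fixes $a$ if and only if $\langle H,a\rangle$ does. Thus $P_n=C^{\{a\}}(Y_n)$. By Proposition \ref{p:conn} and \eqref{eq:serre}, $H_t(P_{n+1})=0$ for $t\leq n$. Apply Lemma \ref{l:quillen} with $f(t)=2t$.
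\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
For $n\geq1$, the space $\CG_n[O]$ is the disjoint union of the $Y_n(G)$, over all subgroups $G$ that contain $O$ and have $O$ as an orbit. For $Y_n=Y_n(G)$ we have $P_n=F^{\{a\}}_n$. By Proposition \ref{p:key}, $H_t(P_{n+1})=0$ for $n\geq3t+3|O|-2$. Apply Lemma \ref{l:quillen} with $f(t)=3t+3|O|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:key}]
We use descending induction on $|A|$. The case $A=O$ follows from Lemma \ref{l:full}. Now let $A\neq O$, and put
\[
\mu=3|O|-2|A|,\qquad V_{t,n}=H_t(F^A_n).
\]
We show that $V_{t,n}=0$ for $n>3t+\mu$ by a second induction, on $t$.

\emph{Relations.} On the groups $V_{t,n}$ we have
\begin{equation}\label{eq:relations}
[b]=0\quad\text{for }b\in A,\qquad\qquad[b][v]=[v][v^{-1}bv]\quad\text{for }b,v\in O.
\end{equation}
The first follows from \eqref{eq:homotopy}, since $\hat h_b$ preserves $F^A$ when $b\in A$. The second follows by composing the homotopies of Lemma \ref{l:cut}(ii) with $d_1$.

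\emph{Adding one charge.} Let $v\in O\smallsetminus A$. Filter $F^{A\cup\{v\}}_n$ by the position $l$ of the last letter $v$, with $l=0$ if there is none. (Compare the treatment of injective words in \cite{Ker}.) A face $d_j$ preserves $l$ if $j>l$ and lowers it otherwise. By Lemma \ref{l:cut}(i), the maps $\hat h_u$ identify the first page of the spectral sequence:
\[
E^1_{l,t}=\bigoplus_uV_{t,n-l}\Longrightarrow H_{l+t}(F^{A\cup\{v\}}_n).
\]
Here $u$ runs over the words of length $l$ in $A\cup\{v\}$ that end in $v$, and $u$ is empty if $l=0$. In particular, columns $0$ and $1$ each have a single summand.

For a cycle $c$ of $F^A$, equation \eqref{eq:homotopy} gives
\[
\partial(\hat h_vc)=h_vc,\qquad\partial(\hat h_b\hat h_vc)=h_b\hat h_vc-\hat h_bh_vc.
\]
So $d^1\colon E^1_{1,t}\to E^1_{0,t}$ is $[v]$. By Lemma \ref{l:cut}(ii), the term $h_b\hat h_vc$ represents $[v^{-1}bv]c$ in $E^1_{1,t}$. The term $\hat h_bh_vc$ has filtration $0$ if $b\in A$, and represents $[v]c$ if $b=v$. Hence, on the summand of the two-letter word $u=bv$,
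\begin{equation}\label{eq:d1}
d^1\colon E^1_{2,t}\to E^1_{1,t}\quad\text{ is }\quad
\begin{cases}[v^{-1}bv]&\text{if }b\in A,\\0&\text{if }b=v.\end{cases}
\end{equation}

We claim that
\begin{equation}\label{eq:E2}
E^2_{l,t}=0\qquad\text{for }l\in\{0,1\}\text{ and }n\geq3t+\mu+2l.
\end{equation}
The abutment vanishes by the induction on $|A|$, since $n>3(t+l)+\mu-2$. No higher differential leaves these columns. The source of an incoming $d^j$, with $j\geq2$, is a subquotient of a sum of copies of $V_{t-j+1,n-l-j}$. This vanishes by the induction on $t$, since
\[
n-l-j\geq3t+\mu-j>3(t-j+1)+\mu.
\]
This proves \eqref{eq:E2}. Its case $l=0$ says that
\begin{equation}\label{eq:onto}
[v]\colon V_{t,n-1}\to V_{t,n}\ \text{ is surjective for every $v\in O\smallsetminus A$ and $n\geq3t+\mu$.}
\end{equation}

\emph{Conclusion.} Fix $v\in O\smallsetminus A$ and $n>3t+\mu$. There are two cases.

Suppose that $v'=v^{-1}bv$ lies outside $A$ for some $b\in A$. By \eqref{eq:onto}, both maps in
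\[
V_{t,n-2}\xrightarrow{\ [v']\ }V_{t,n-1}\xrightarrow{\ [v]\ }V_{t,n}
\]
are surjective. By \eqref{eq:relations}, their composite is $[b][v]=0$. Thus $V_{t,n}=0$.

Suppose instead that $v^{-1}Av\subseteq A$. Then the differential \eqref{eq:d1} is zero, by \eqref{eq:relations}. So the case $l=1$ of \eqref{eq:E2} says that $[v]\colon V_{t,k}\to V_{t,k+1}$ is injective for every $k>3t+\mu$. By Proposition \ref{p:torsion}, each element of $V_{t,n}$ is annihilated by a power of $[v]$. Thus again $V_{t,n}=0$.
\end{proof}

\section{Sharpness}\label{s:sharp}

All bundles in this section are trivial.

\begin{proof}[Proof of Theorem \ref{thm:C}(i)]
For surjectivity, take $M=D^d$ and $X$ a point. The mod $2$ homology of the configuration spaces of $\bR^d$ is a polynomial ring, whose generators include the class of one particle and the class of a pair making a half-turn \cite{Coh}. So the $i$-torus of $i$ independently turning pairs does not come from $2i-1$ particles.

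For injectivity, let $M$ be $S^1\times S^{d-1}$ minus an open ball, let $X=K(\bZ/2,d-1)$, and let $a$ be the non-trivial charge. Let $Y_n$ be the part of $\CG_n[\{a\}]$ with no other particles. By duality, the homotopy class of a section is a class in $H_1(M,z\cup\partial M;\bF_2)$ whose boundary involves every particle.

For $n\geq1$, represent this class by $n$ paths from $*$ to the particles, and lift them to the based double cover of $M$ that unwraps $S^1$. This gives a lift of $z$, well defined up to changing an even number of its points. The ordered lifts so obtained form a principal $W$-bundle over $Y_n$, where $W$ is the group of signed permutations of the coordinates $u_1,\dots,u_n$ of $\bR^n$ with an even number of signs.

Let $y_0,y_1\in Y_0$ correspond to $0$ and $[S^1]$. They lie in different components, but $h_a(y_0)$ and $h_a(y_1)$ are joined by moving the particle around $S^1$. This settles the case $i=0$.

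For $i\geq1$, glue to $y_\epsilon$ a half-ball containing $i$ turning pairs, to obtain tori $\theta_\epsilon\colon(S^1)^i\to Y_{2i}$ for $\epsilon=0,1$. The sections on the half-ball are a contractible choice, since $\Omega^{d-1}X$ has contractible components. We have $h_a\theta_0\simeq h_a\theta_1$, by moving the new particle past the pairs and then around $S^1$. It remains to distinguish the homology classes of $\theta_0$ and $\theta_1$.

On fundamental groups, $\theta_\epsilon$ sends the $i$ generators to the reflections in the hyperplanes
\[
u_1=(-1)^\epsilon u_2,\quad u_3=u_4,\quad\dots,\quad u_{2i-1}=u_{2i}.
\]
Let $W_\epsilon\cong(\bZ/2)^i$ be the group that they generate, and $L_\epsilon$ its fixed subspace. Every signed permutation preserving $L_0$ has an even number of signs, and a single sign change takes $L_0$ to $L_1$. So $L_1$ is not a $W$-translate of $L_0$.

Let $\omega\in H^i(W;\bF_2)$ be the transfer, from the stabiliser of $L_0$, of the Stiefel--Whitney class $w_i(\bR^{2i}/L_0)$. Transfers from proper subgroups of $W_\epsilon$ vanish mod $2$. By the double coset formula, $\omega$ therefore restricts on $W_\epsilon$ to $\sum_Lw_i(\bR^{2i}/L)$, where $L$ runs over the $W_\epsilon$-invariant $W$-translates of $L_0$. As a representation of $W_\epsilon$, the space $\bR^{2i}$ is the sum of the trivial representation $L_\epsilon$ and the $i$ coordinate characters. So the term for $L$ is zero unless $L=L_\epsilon$, in which case it evaluates to $1$ on the torus. Thus $\langle\omega,\theta_0\rangle=1$ and $\langle\omega,\theta_1\rangle=0$.
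\end{proof}

For the second part, let $\Hur_n$ be the Hurwitz space of all based $S_3$-covers of the disc with $n$ branch points whose monodromies are transpositions. For $n\geq1$ it is the disjoint union of $\CHur_n$ and three copies of the configuration space of the plane. We use the following results, with coefficients in $\bC$.

\begin{itemize}
\item There is a central homogeneous element $U\in\bigoplus_nH_0(\Hur_n)$ of positive degree such that, for each $i$, multiplication by $U$ is an isomorphism on $H_i(\Hur_n)$ for large $n$ \cite[Theorem 6.1]{EVW}.
\item For each $i$ and large $n$, each component of $\CHur_n$ has the same $H_i$ as the configuration space of the plane \cite[Theorem 1.4.2]{LL1}. This group is zero for $i\geq2$.
\item There is an isomorphism of bigraded rings $H_i(\Hur_n)\cong\Ext_{\mathfrak A}^{n-i,n}(\bC,\bC)$, where $\mathfrak A$ is a quantum shuffle algebra \cite{ETW}. This is a connected graded braided Hopf algebra. Its Hopf subalgebra generated in degree $1$ is the $12$-dimensional Fomin--Kirillov algebra $\mathfrak B$, and $\mathfrak A$ is free over $\mathfrak B$ \cite[\S6.3]{HS}.
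\item There is an isomorphism $\Ext_{\mathfrak B}(\bC,\bC)\cong S[Z]$, where $S$ is the diagonal subalgebra and $Z\in\Ext^{4,6}$ is a polynomial generator \cite{SV}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:C}(ii)]
Suppose that such $\lambda$ and $\mu$ exist. We may assume that $1\leq\lambda<3$. Call a bigraded vector space \emph{bounded} if it is supported in a half-plane $n\leq\lambda i+\mathrm{const}$, where $\Ext^{s,n}$ is placed at $i=n-s$.

By the assumed stability and the second result above, $H_i(\Hur_n)=0$ for $i\geq2$ and $n>\lambda i+\mu$. Together with the first result for $i=0,1$, this shows that the kernel and cokernel of $U$ on $\Ext_{\mathfrak A}(\bC,\bC)$ are bounded. Equivalently, $\Ext_{\mathfrak A}(\bC,N)$ is bounded, where $N$ is the cone of $U$ in the derived category of graded $\mathfrak A$-modules.

Filter the module $L=\mathfrak A\otimes_{\mathfrak B}\bC$ by degree. Its graded pieces are trivial modules in degrees $j\geq0$, and only finitely many contribute to each internal degree of $\Ext_{\mathfrak A}(L,N)$. A shift by $j$ moves $(n,i)$ to $(n+j,i+j)$, which preserves our half-plane because $\lambda\geq1$. So $\Ext_{\mathfrak A}(L,N)$ is bounded. By freeness it equals $\Ext_{\mathfrak B}(\bC,N)$, and hence the cokernel of $U$ on $S[Z]$ is bounded.

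However, $U$ restricts to an element of $S$ of positive degree, so every power $Z^j$ is non-zero in this cokernel. It lies at $(n,i)=(6j,2j)$, which contradicts $\lambda<3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}(iii)]
Let $a$ and $b$ be the free generators, and put $a'=b^2ab^{-2}$. Consider a configuration-section with charges $(a',\dots,a',b)$, where $a'$ occurs $n+1$ times. These charges generate the free group, so it lies in $\CG_{n+1}[O]$. Its total charge is $b^2a^{n+1}b^{-1}$. If its component met the image of $h_a$, then
\[
a^{-1}b^2a^{n+1}b^{-1}
\]
would be a product of conjugates of $a$ and $b$.

In a word written as such a product, each negative letter can be joined to its own inverse letter by a system of pairwise disjoint chords above the word. This property survives the cancellation of two adjacent inverse letters: splice the two chords ending at them, or erase the chord if there is only one. It therefore holds for the reduced word. But in the displayed word, a chord from $a^{-1}$ to any $a$ crosses a chord from $b^{-1}$ to any $b$.
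\end{proof}

\begin{thebibliography}{GRW}
\small
\bibitem[BM]{BM} A. Bianchi and J. Miller, \emph{Polynomial stability of the homology of Hurwitz spaces}, arXiv:2303.11194.
\bibitem[Coh]{Coh} F. R. Cohen, \emph{The homology of $\mathcal C_{n+1}$-spaces, $n\geq0$}, in: The homology of iterated loop spaces, Lecture Notes in Math. 533, Springer, 1976.
\bibitem[ETW]{ETW} J. S. Ellenberg, T. Tran and C. Westerland, \emph{Fox--Neuwirth--Fuks cells, quantum shuffle algebras, and Malle's conjecture for function fields}, arXiv:1701.04541.
\bibitem[EVW]{EVW} J. S. Ellenberg, A. Venkatesh and C. Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. 183 (2016).
\bibitem[GRW]{GRW} S. Galatius and O. Randal-Williams, \emph{Homological stability for moduli spaces of high dimensional manifolds. I}, J. Amer. Math. Soc. 31 (2018).
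\bibitem[Hat]{Hat} A. Hatcher, \emph{On triangulations of surfaces}, Topology Appl. 40 (1991).
\bibitem[HW]{HW} A. Hatcher and N. Wahl, \emph{Stabilization for mapping class groups of 3-manifolds}, Duke Math. J. 155 (2010).
\bibitem[HS]{HS} I. Heckenberger and H.-J. Schneider, \emph{Hopf algebras and root systems}, Math. Surveys Monogr. 247, Amer. Math. Soc., 2020.
\bibitem[Ker]{Ker} M. Kerz, \emph{The complex of words and Nakaoka stability}, Homology Homotopy Appl. 7 (2005).
\bibitem[Kra]{Kra} M. Krannich, \emph{Homological stability of topological moduli spaces}, Geom. Topol. 23 (2019).
\bibitem[KM]{KM} A. Kupers and J. Miller, \emph{$E_n$-cell attachments and a local-to-global principle for homological stability}, Math. Ann. 370 (2018).
\bibitem[LL1]{LL1} A. Landesman and I. Levy, \emph{Homological stability for Hurwitz spaces and applications}, arXiv:2503.03861.
\bibitem[LL2]{LL2} A. Landesman and I. Levy, \emph{The stable homology of Hurwitz modules and applications}, arXiv:2510.02068.
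\bibitem[Ma]{Ma} Z. Y. Ma, \emph{Optimal homological stability: bounding secondary terms of Cohen--Lenstra moments and $S_d$-fields over $\bF_q[t]$}, arXiv:2611.23721.
\bibitem[PT]{PT} M. Palmer and U. Tillmann, \emph{Configuration-mapping spaces and homology stability}, arXiv:2007.11607.
\bibitem[Put]{Put} A. Putman, \emph{Partial Torelli groups and homological stability}, Algebr. Geom. Topol. 23 (2023).
\bibitem[SV]{SV} D. \c{S}tefan and C. Vay, \emph{The cohomology ring of the 12-dimensional Fomin--Kirillov algebra}, Adv. Math. 291 (2016).
\bibitem[Wen]{Wen} H. Wen, \emph{The rational Picard group of simple Hurwitz spaces}, arXiv:2611.37988.
\end{thebibliography}

\end{document}
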